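\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lemm}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\re}{Re}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\allowdisplaybreaks

\title{Kajihara's transformation formula and the mutation conjecture for quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the mutation (Seiberg duality) conjecture of Benini--Park--Zhao and Ruan for the $I$-functions of arbitrary graded quivers with potential.
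A mutation identifies the critical loci and the state spaces, and it changes the $I$-function by a cluster transformation and an explicit factor.
For geometric phases we deduce the conjecture in all genera.
The proof lifts a limit of Kajihara's transformation formula from torus fixed points to the cohomology of vanishing cycles.
\end{abstract}

\section{Introduction}
Euler's transformation formula
\begin{align}\label{euler}
{}_2F_1\left(\begin{array}{c}\alpha,\beta\\ \gamma\end{array};y\right)
=(1-y)^{\gamma-\alpha-\beta}\,{}_2F_1\left(\begin{array}{c}\gamma-\alpha,\gamma-\beta\\ \gamma\end{array};y\right)
\end{align}
has a meaning in enumerative geometry.
A point of $\mathbb{P}^1$ is both a quotient and a subspace of $\mathbb{C}^2$, so the total space of $\mathcal{O}(-1)^{\oplus2}$ over $\mathbb{P}^1$ has two presentations by quivers.
These quivers differ by a mutation, and the two series in \eqref{euler} are their $I$-functions at a torus fixed point.

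Benini--Park--Zhao \cite{BPZ} argued that the same happens in any two-dimensional quiver gauge theory, and that the K\"ahler variables transform like the $y$-variables of a cluster algebra \cite{FZ}.
Ruan \cite{Ru} formulated this as the \emph{mutation conjecture}: if two quivers with potential are related by a mutation, then the Gromov--Witten theories of their critical loci, in matching phases, agree after the cluster transformation.
The known cases are genus zero identities of $I$-functions.
Besides the case of one gauge vertex (see \cite{BPZ,DW,GL}), they are due to Zhang \cite{Zh} for quivers of type $A_n$, to He--Zhang \cite{HZ} for star-shaped quivers and type $D_3$, and to Priddis--Shoemaker--Wen \cite{PSW} for quiver bundles related to determinantal varieties.
As far as we know, the general case has remained open.

Kajihara \cite{Ka} extended \eqref{euler} to a transformation between multiple $q$-hypergeometric series of different dimensions.
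Nobukawa \cite{No} used such a transformation, followed by termwise limits, to replace an $M$-fold sum by a single Jackson integral.
We also apply a transformation of Kajihara, at one vertex of a quiver, where it replaces a $v$-fold sum by an $(N_f-v)$-fold sum.
That Kajihara's formula is an identity of vortex partition functions was observed in \cite{OS,OY,Yo}.

Our main results are Theorem \ref{thmmut} and Theorem \ref{thmgenus}.
Theorem \ref{thmmut} applies to every quiver with an integrally graded potential, and to every vertex $k$ without a loop.
It gives an isomorphism $\kappa$ of state spaces such that
\begin{align}
\kappa\bigl(I(y)\bigr)=(\mbox{explicit factor})\times I'(y'),
\end{align}
where $y\mapsto y'$ is the cluster transformation.
The critical locus may be singular, and no torus action is required.
Theorem \ref{thmgenus} treats geometric phases, such as smooth projective quiver varieties and their iterated mutations.
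It proves the conjecture there in all genera, with descendants.
In non-geometric phases we make no claim about higher genus.

A general critical locus has too few torus fixed points for a comparison by localization.
The new point is that the vertex $k$ can be separated from the rest of the quiver, and that the resulting local space has a large torus.
We show that its cohomology relative to the potential is torsion free.
Kajihara's formula then lifts to this relative cohomology, and from there it can be pushed forward to any quiver.

Section \ref{secpre} recalls Kajihara's formula and defines $I$-functions and mutations.
Section \ref{secmut} proves the mutation formula, and section \ref{secgw} specializes it to Gromov--Witten invariants.
Section \ref{secsum} contains a summary and some remaining questions.
Two technical points are checked in Appendix \ref{app}.

\section{Preliminaries}\label{secpre}
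For a multi-index $l$ and a variable $z$, we write
\begin{align}
&(x)_m=\prod_{h=0}^{m-1}(1-xq^h),\qquad \Delta(x)=\prod_{i<j}(x_i-x_j),\qquad |l|=\sum_j l_j,\\
&[x]_m=\prod_{h=1}^{m}(x+hz)\quad(m\geq0),\qquad [x]_m=\prod_{h=m+1}^{0}(x+hz)^{-1}\quad(m<0).
\end{align}
The symbol $[x]^\circ_m$ denotes $[x]_m$ with the factor $h=0$ omitted.
For all integers $m$ and $l$ we have
\begin{align}\label{rules}
[x]_{m+l}=[x]_m[x+mz]_l,\quad
[-x]_{-m-1}=\frac{(-1)^{m+1}}{x[x]_m},\quad
[x]_m[-x]_{-m}=(-1)^m\frac{x+mz}{x}.
\end{align}

\begin{prop}[Kajihara's Euler transformation {\cite[Theorem 1.1]{Ka}}]
Let $\{1,\ldots,N\}=J\sqcup K$ and $c=q^{-|K|}\prod_{i=1}^N(\xi_i/\eta_i)$.
As power series in $u$,
\begin{align}
\notag&\sum_{l\in\mathbb{Z}_{\geq0}^J}u^{|l|}\frac{\Delta(\xi_Jq^l)}{\Delta(\xi_J)}\prod_{j\in J}\prod_{i=1}^N\frac{(\xi_j/\eta_i)_{l_j}}{(q\xi_j/\xi_i)_{l_j}}\\
\label{kaji}&=\frac{(cu)_\infty}{(u)_\infty}\sum_{l\in\mathbb{Z}_{\geq0}^K}(cu)^{|l|}\frac{\Delta(\xi_K^{-1}q^l)}{\Delta(\xi_K^{-1})}\prod_{j\in K}\prod_{i=1}^N\frac{(q\eta_i/\xi_j)_{l_j}}{(q\xi_i/\xi_j)_{l_j}}.
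\end{align}
\end{prop}

\begin{cor}\label{corkaji}
Let $N_a\leq N_f$ and $\{1,\ldots,N_f\}=J\sqcup K$. We put
\begin{align}
\Phi_J(\nu,\mu;u)&=\sum_{l\in\mathbb{Z}_{\geq0}^J}u^{|l|}\frac{\Delta(\nu_J+lz)}{\Delta(\nu_J)}\prod_{j\in J}\frac{\prod_{i=1}^{N_a}[\nu_j-\mu_i-z]_{l_j}}{\prod_{i=1}^{N_f}[\nu_j-\nu_i]_{l_j}},\\
\Phi'_K(\nu,\mu;u)&=\sum_{l\in\mathbb{Z}_{\geq0}^K}u^{|l|}\frac{\Delta(\nu_K-lz)}{\Delta(\nu_K)}\prod_{j\in K}\frac{\prod_{i=1}^{N_a}[\mu_i-\nu_j]_{l_j}}{\prod_{i=1}^{N_f}[\nu_i-\nu_j]_{l_j}}.
\end{align}
Then $\Phi_J(\nu,\mu;u)=C(u)\,\Phi'_K(\nu,\mu;(-1)^{N_f-N_a}u)$, where
\begin{align}
C(u)=\begin{cases}
(1-u)^{|K|+(\sum\mu_i-\sum\nu_j)/z}&(N_a=N_f),\\
e^{u/z}&(N_a=N_f-1),\\
1&(N_a\leq N_f-2).
\end{cases}
\end{align}
\end{cor}
\begin{proof}
Each coefficient of a power of $u$ is a finite sum, so we may take limits termwise.
For $N_a=N_f$, set $q=e^{\varepsilon z}$, $\xi_j=e^{\varepsilon\nu_j}$, $\eta_i=e^{\varepsilon\mu_i}$ in \eqref{kaji} and let $\varepsilon\to0$.
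To lower $N_a$ by one, replace $u$ by $-u/\mu_{N_a}$ and let $\mu_{N_a}\to\infty$.
\end{proof}

\begin{defn}\label{defmodel}
A \emph{model} consists of the following data.
\begin{itemize}
\item A finite quiver with gauge vertices and frozen vertices, and a vector space $V_i$ of dimension $v_i$ at each vertex. We put $G=\prod_{i:\,\mathrm{gauge}}GL(V_i)$ and $V=\bigoplus_{a:i\to j}\Hom(V_i,V_j)$.
\item A charge $r_a\in\mathbb{Z}$ for each arrow, and a potential $W:V\to\mathbb{C}$ which is a finite linear combination of traces of cycles of total charge $1$. The case $W=0$ is allowed.
\item A torus $T$, possibly trivial, which acts on the frozen spaces, scales each arrow by a character, and preserves each cycle in $W$.
\item A phase, that is, a character $\theta=\prod_i\det_i^{\theta_i}$ of $G$.
\end{itemize}
\end{defn}
Following King \cite{Ki}, a point $x\in V$ is stable if $\langle\theta,\lambda\rangle>0$ for every nontrivial cocharacter $\lambda$ of $G$ such that $\lim_{t\to0}\lambda(t)x$ exists.
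Semistability is defined with $\geq$.
The stabilizer of a stable point is finite and connected, hence trivial.
So $X=V^{\mathrm{s}}/G$ is smooth.
We denote by $Z\subset X$ the critical scheme of $W$.
Since $W$ has charge $1$, it vanishes on $Z$.

Cohomology is taken with rational coefficients, and it is always $T$-equivariant.
For a holomorphic function $W$ on a complex manifold $Y$, we put
\begin{align}
H(Y,W)=H^*(Y,\{\re W>0\}).
\end{align}
A proper holomorphic map $f:Y_1\to Y$ of manifolds has a Gysin map $f_*:H(Y_1,W\circ f)\to H(Y,W)$.
Gysin maps are compatible with composition, with smooth base change and with change of the acting group.

\begin{defn}
The \emph{state space} of a model is $\mathcal{H}=H^*(Z,\varphi_W)$, where $\varphi_W=R\Gamma_{\{\re W\leq0\}}(\mathbb{Q}_X)|_Z$ is the complex of vanishing cycles, up to a shift.
It is an $H^*(Z)$-module, and it receives a restriction map from $H(X,W)$.
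\end{defn}

Let $d$ be a cocharacter of the diagonal torus of $G$.
For a weight $w$ of $V$, counted with multiplicity, let $r_w$ be the charge of its arrow.
Let $V(d)\subset V$ be spanned by the weight vectors with $\langle w,d\rangle\geq r_w$.
It is preserved by the parabolic subgroup $P(d)$ whose roots $\alpha$ satisfy $\langle\alpha,d\rangle\geq0$.
The manifold $X(d)=(V(d)\cap V^{\mathrm{s}})/P(d)$ is closed in a flag bundle over $X$, so $\mathrm{ev}_d:X(d)\to X$ is proper.
In each monomial of $W$ the numbers $\langle w,d\rangle-r_w$ add up to $-1$.
Hence $W$ vanishes on $V(d)$, and $\mathrm{ev}_{d*}$ maps $H^*(X(d))$ to $H(X,W)$.

\begin{defn}\label{defI}
We regard roots and weights as equivariant Chern roots, and we expand in $z^{-1}$.
The \emph{$I$-function} is the series
\begin{align}\label{eqI}
I(y)=\sum_{d:\,\mathrm{dominant}}y^d\,\mathrm{ev}_{d*}\gamma(d),\qquad
\gamma(d)=\frac{\prod_\alpha[\alpha]^\circ_{\langle\alpha,d\rangle}}{\prod_w[w]^\circ_{\langle w,d\rangle-r_w}},
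\end{align}
with coefficients in $\mathcal{H}((z^{-1}))$, where $y^d=\prod_iy_i^{\langle\det_i,d\rangle}$.
\end{defn}
We give $y_i$ the degree $\theta_i$.
Only finitely many terms of \eqref{eqI} have degree below a given bound (Appendix \ref{app1}).
All series in $y$ below are of this kind.

\begin{rem}\label{remI}
The spaces $X(d)$ are the $\mathbb{C}^*$-fixed loci of Landau--Ginzburg quasimaps from $\mathbb{P}^1$ which are regular at $\infty$, and $\gamma(d)$ is the inverse Euler class of the virtual normal bundle (cf.\ \cite{FJR,Sh}).
If $W=0$ and $r=0$, then \eqref{eqI} is the small $I$-function of Ciocan-Fontanine--Kim \cite{CK}, in the form given by Webb \cite{We}.
At an isolated $T$-fixed point, localization turns $[\ ]^\circ$ into $[\ ]$.
By \eqref{rules}, a weight $-w$ of charge $1$ then contributes $(-1)^{m+1}w[w]_m$ with $m=\langle w,d\rangle$.
Up to sign, this is the quantum Lefschetz factor of the equation imposed by that arrow, as used in \cite{HZ,Zh}.
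\end{rem}

We now fix a gauge vertex $k$ without a loop, and put $v=v_k$ and
\begin{align}
F=\bigoplus_{f:i\to k}V_i,\qquad A=\bigoplus_{g:k\to j}V_j,\qquad N_f=\dim F,\qquad N_a=\dim A.
\end{align}
The summands are twisted by the $T$-characters of the arrows, so that
\begin{align}
V=R\oplus\Hom(F,V_k)\oplus\Hom(V_k,A)\ni(\rho,\phi,\psi)
\end{align}
as $G\times T$-modules, where $R$ collects the other arrows.
Replacing each passage of a cycle through $k$ by a block of a matrix $M\in\Hom(F,A)$, we obtain a function $[W]$ with $W=[W](\rho,\psi\phi)$.
Let $b_i^+$ be the number of arrows $i\to k$, and $b_i^-$ the number of arrows $k\to i$.
We assume
\begin{align}\label{assume}
\theta_k>0,\qquad N_f\geq N_a,\qquad v':=N_f-v\geq0.
\end{align}
For the case $\theta_k<0$, see Remark \ref{remphase}.

\begin{defn}[cf.\ \cite{AO,BPZ,DWZ}]
The \emph{mutation} at $k$ replaces $V_k$ by a space $V_k'$ of dimension $v'$. It is the model with
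\begin{align}
&V'=R\oplus\Hom(F,A)\oplus\Hom(V_k',F)\oplus\Hom(A,V_k')\ni(\rho,M,\phi^*,\psi^*),\\
&W'=[W](\rho,M)+\tr(M\phi^*\psi^*),\qquad
\theta_k'=-\theta_k,\qquad \theta_i'=\theta_i+b_i^+\theta_k\quad(i\neq k).
\end{align}
The composite arrow $[gf]$ has charge $r_f+r_g$.
The reversed arrows $f^*$ and $g^*$ have charges $-r_f$ and $1-r_g$.
\end{defn}
Objects of the mutated model carry a prime.
The removal of $2$-cycles is treated in section \ref{subsec2cyc}.

\section{Mutation formula for the $I$-function}\label{secmut}
We first identify the critical loci and the state spaces.
We then compare the $I$-functions.

\subsection{Critical loci and state spaces}
Let $G_0$ be the product of the $GL(V_i)$ over the gauge vertices $i\neq k$.
At a semistable point of $V$ the map $\phi$ is surjective; otherwise a cocharacter of weight $-1$ on a complement of its image would destabilize.
Likewise $\phi^*$ is injective at a semistable point of $V'$.
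We divide the loci where these conditions hold by $GL(V_k)$ and $GL(V_k')$, and obtain $U=R\times Y$ and $U'=R\times Y'$ with
\begin{align}
Y&=\{(S,M)\mid S\in\mathrm{Gr}(v',F),\ M\in\Hom(F,A),\ M|_S=0\},\\
Y'&=\{(S,M,p)\mid S\in\mathrm{Gr}(v',F),\ M\in\Hom(F,A),\ p\in\Hom(A,S)\}.
\end{align}
Here $S=\ker\phi$ and $M=\psi\phi$ on $Y$, while $S=\operatorname{im}\phi^*$ and $p=\phi^*\psi^*$ on $Y'$.
The varieties $X$ and $X'$ are the quotients by $G_0$ of open subsets of $U$ and $U'$.

Let $\iota:L\to U'$ be the submanifold $M|_S=0$, and let $\pi:L\to U$ be the vector bundle which forgets $p$.
Since $W'=[W]+\tr(Mp)$, we have $W'\circ\iota=W\circ\pi$.
This gives a map
\begin{align}
\kappa=\iota_*\pi^*:H_{G_0}(U,W)\to H_{G_0}(U',W').
\end{align}
The next proposition is a moduli version of the mutation of representations in \cite{DWZ}; see also \cite{Na}.

\begin{prop}\label{propcrit}
The map $\pi$ restricts to an isomorphism $\Crit(W'|_{U'})\to\Crit(W|_U)$, which matches the stable points and the semistable points.
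In particular $Z'\cong Z$.
The map $\kappa$ induces an $H^*(Z)$-linear isomorphism $\kappa:\mathcal{H}\to\mathcal{H}'$.
\end{prop}
\begin{proof}
Locally on the Grassmannian, fix a complement of $S$ in $F$.
Then $U'$ has coordinates $(u,m,p)$ with $u\in U$ and $m=M|_S$, and $[W]=W(u)+\tr(m\,h(u,m))$ for a holomorphic map $h$.
With $\tilde p=p+h$ we obtain
\begin{align}\label{normal}
W'=W(u)+\tr(m\tilde p),\qquad L=\{m=0\},\qquad \pi(u,0,\tilde p)=u.
\end{align}
The isomorphism of critical schemes follows.

Next we compare stability at corresponding critical points.
Call a cocharacter $\lambda$ of $G_0$ admissible if $(\rho,M)$ has a limit under $\lambda$.
It defines decreasing filtrations $F^h$ and $A^h$ by weight $\geq h$.
We write $\deg$ for the sum of the weights of a filtered space.

A cocharacter of $G$ has a limit at $(\rho,\phi,\psi)$ if and only if its $G_0$-part $\lambda$ is admissible, $\phi F^h\subset V_k^h$ and $\psi V_k^h\subset A^h$.
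For admissible $\lambda$, the filtration $V_k^h=\phi F^h$ is allowed and is the smallest one.
As $\theta_k>0$, it is the unique filtration which minimizes the pairing with $\theta$. The minimum is
\begin{align}\label{minimum}
\langle\theta|_{G_0},\lambda\rangle+\theta_k\deg(F/S).
\end{align}
On the other side, the conditions are that $\lambda$ is admissible, $S^h\subset F^h$ and $pA^h\subset S^h$.
At a critical point $p=-\partial[W]/\partial M$.
This is a $G_0$-equivariant polynomial map of $(\rho,M)$, so $pA^h\subset F^h$ for admissible $\lambda$.
Hence $S^h=S\cap F^h$ is allowed and is the largest filtration.
As $\theta_k'<0$, it is the unique minimizer.
The minimum is $\langle\theta|_{G_0},\lambda\rangle+\theta_k\deg F-\theta_k\deg S$, which equals \eqref{minimum}.
For trivial $\lambda$ both minimizers are trivial.
So on either side, stability means that \eqref{minimum} is positive for every nontrivial admissible $\lambda$, and semistability means that it is nonnegative.

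Finally, the pullback $\pi^*$ and the Gysin map $\iota_*$ come from morphisms of complexes of sheaves.
On the common critical locus they give an equivariant morphism $\varphi_W\to\varphi_{W'}[2v'N_a]$.
By \eqref{normal} and Appendix \ref{app2}, it is an isomorphism on stalks.
\end{proof}

\subsection{The mutation formula}
We put $\sigma=(-1)^{v'}$, $\rho_F=\sum_{f:i\to k}r_fv_i$, $\rho_A=\sum_{g:k\to j}r_gv_j$, $D=c_1(A)-c_1(F)$, and
\begin{align}
(\Lambda,\tau)=\begin{cases}
\bigl(1+\sigma y_k,\ D\log(1+\sigma y_k)\bigr)&(N_a=N_f),\\
(1,\ \sigma y_k)&(N_a=N_f-1),\\
(1,\ 0)&(N_a\leq N_f-2).
\end{cases}
\end{align}

\begin{thm}\label{thmmut}
Let $k$ be a gauge vertex without a loop in an arbitrary model, and assume \eqref{assume}.
Under the change of variables
\begin{align}\label{cluster}
y_k'=(-1)^{N_a}y_k^{-1},\qquad y_i'=y_i\,(y_k/\Lambda)^{b_i^+}(\sigma\Lambda)^{b_i^-}\quad(i\neq k),
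\end{align}
we have
\begin{align}\label{main}
\kappa\bigl(I(y)\bigr)=\sigma^{N_a+\rho_A}\,y_k^{\rho_F}\,\Lambda^{v'-\rho_F-\rho_A}\,e^{\tau/z}\,I'(y').
\end{align}
\end{thm}

Two comments on the statement come first.
\begin{rem}
Up to signs, \eqref{cluster} is the mutation of $y$-variables \cite{FZ} when $N_a=N_f$, and its tropical version otherwise.
This is the change of variables predicted in \cite{BPZ,Ru}.
The lowest term of $y_i'$ has degree $\theta_i'$, so the substitution in \eqref{main} is well defined.
\end{rem}
\begin{rem}\label{remphase}
Suppose that $\theta_k<0$ and $N_a\geq N_f$.
Dualize every $V_i$ and reverse every arrow.
This preserves $X$, $W$ and $I$, and it replaces $(\theta_i,y_i)$ by $(-\theta_i,y_i^{-1})$.
So the theorem applies again, with $v'=N_a-v$.

Thus the theorem covers all phases with $\theta_k\neq0$ and $\theta_k(N_f-N_a)\geq0$.
This is the meaning of ``matching phases'': it says that the rank $\max(N_f,N_a)-v$ prescribed by the conjecture is the rank of $\ker\phi$, or of $\operatorname{coker}\psi$.
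The character $\det V$ has $k$-th exponent $N_f-N_a$, and mutation sends it to $\det V'$.
So the condition holds along any given finite sequence of mutations if $\theta$ is a generic perturbation of a large multiple of $\det V$.
\end{rem}

The proof rests on an identity which involves only $F$ and $A$.
Let $F$ and $A$ be graded spaces, with bases of degrees $n_1,\ldots,n_{N_f}$ and $m_1,\ldots,m_{N_a}$.
We put $\deg F=\sum n_j$ and $\deg A=\sum m_i$.
A linear map is called filtered if it preserves the filtrations by degree $\geq h$.
Let $\hat P\subset GL(F)\times GL(A)$ be the group of filtered automorphisms.
Let $\hat T$ be its diagonal torus, with weights $\nu_j$ on $F$ and $\mu_i$ on $A$.
We put
\begin{align}
Y'_+=\{(S,M,p)\in Y'\mid M\mbox{ is filtered}\},\qquad \omega=\tr(Mp).
\end{align}
The $\hat T$-fixed points of $Y'$ are $x_K=(S_K,0,0)$, where $S_K$ is the coordinate subspace given by a subset $K$ with $|K|=v'$.
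We denote the complement of $K$ by $J$.

\begin{lemm}\label{lemminj}
Push a class of $H_{\hat P}(Y'_+,\omega)$ forward to $H^*_{\hat P}(Y')$, and restrict it to the points $x_K$.
The resulting map is injective.
\end{lemm}
\begin{proof}
Since $\hat P$-equivariant cohomology embeds in $\hat T$-equivariant cohomology, we may work with $\hat T$.
Let $B$ be the manifold of pairs $(S,M)$ with $M$ filtered, and let $Y_+=B\cap Y$.
The function $\omega$ is linear on the fibers of the vector bundle $Y'_+\to B$.
It vanishes on a fiber exactly over $Y_+$.
So $\{\re\omega>0\}$ is a bundle of half-spaces over $B\setminus Y_+$, and
\begin{align}
H_{\hat T}(Y'_+,\omega)\cong H^*_{\hat T}(B,B\setminus Y_+)\cong H^{\mathrm{BM}}_{\hat T}(Y_+).
\end{align}
(This is the dimensional reduction of \cite{Da}.)

Choose a Borel subgroup of $GL(F)$ which contains the diagonal torus and preserves the filtration.
It acts on $Y_+$, so $Y_+$ is a vector bundle over each of its orbits in $\mathrm{Gr}(v',F)$.
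Thus $Y_+$ is paved by $\hat T$-invariant affine spaces, and $H^{\mathrm{BM}}_{\hat T}(Y_+)$ is free over $H^*_{\hat T}(\mathrm{pt})$.
All the fixed points of $B$, $Y'_+$ and $Y'$ lie in $Y_+$.
By the localization theorem, our map becomes an isomorphism over the fraction field.
Since its source is free, it is injective.
\end{proof}

For a grading $s$ of $V_k$, let $E(s)$ be the space of triples $(\phi,\psi,p)$, modulo filtered automorphisms of $V_k$, such that
\begin{center}
$\phi$ is surjective and filtered,\quad $\psi$ is filtered,\quad $p\in\Hom(A,\ker\phi)$.
\end{center}
For a grading $s'$ of $V_k'$, let $E'(s')$ be the space of triples $(M,\phi^*,\psi^*)$, modulo filtered automorphisms of $V_k'$, such that
\begin{center}
$M$ is filtered,\quad $\phi^*$ is injective and filtered,\quad $\psi^*A^h\subset (V_k')^{h+1}$.
\end{center}
Both spaces are smooth, and they map properly to $Y'_+$.
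The function $\omega$ vanishes on $E(s)$ because $Mp=0$, and on $E'(s')$ because $Mp$ strictly raises the filtration.

We define $\gamma_k(s)$ as in \eqref{eqI}, using the roots of $GL(V_k)$ and the weights of $\phi$ and $\psi$.
The index of each bracket is the degree of the corresponding matrix entry.
We define $\gamma'_k(s')$ in the same way from $GL(V_k')$, $M$, $\phi^*$ and $\psi^*$, except that the indices for $\psi^*$ are lowered by $1$.
Summing over gradings up to conjugacy, we put
\begin{align}
\Xi=\sum_sy_k^{|s|}\,\bigl(E(s)\to Y'_+\bigr)_*\gamma_k(s),\qquad
\Xi'=\sum_{s'}(y_k')^{|s'|}\,\bigl(E'(s')\to Y'_+\bigr)_*\gamma'_k(s').
\end{align}
With $y_k'=(-1)^{N_a}y_k^{-1}$, both are Laurent series in $y_k$ over $H_{\hat P}(Y'_+,\omega)((z^{-1}))$.

\begin{prop}\label{proplocal}
We have
\begin{align}\label{local}
\Xi=\sigma^{N_a+\deg A}\,y_k^{\deg F}\,\Lambda^{v'+\deg A-\deg F}\,e^{\tau/z}\,\Xi'.
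\end{align}
\end{prop}
\begin{proof}
By Lemma \ref{lemminj}, we may push forward to $Y'$ and compare at $x_K$.
We put $\tilde\nu_j=\nu_j+n_jz$, $\tilde\mu_i=\mu_i+m_iz$, $n_J=\sum_{j\in J}n_j$, $n_K=\sum_{j\in K}n_j$ and
\begin{align}
\mathsf{e}=\prod_{j\in K}\prod_i(\mu_i-\nu_j),\qquad
\mathsf{c}^{-1}=\prod_{j\in J}\Bigl(\prod_{j'\in K}[\nu_j-\nu_{j'}]_{n_j-n_{j'}}\prod_i[\mu_i-\nu_j]_{m_i-n_j}\Bigr).
\end{align}
Here and below $i$ runs from $1$ to $N_a$, and an unrestricted index $j$ or $j'$ runs from $1$ to $N_f$.

The fixed points of the spaces $E(s)$ over $x_K$ are the coordinate filtrations of $F/S_K$.
They are given by degrees $s_j=n_j+l_j$ with $l\in\mathbb{Z}_{\geq0}^J$.
The tangent space of $Y'$ minus that of $E(s)$ consists of $\Hom(S_K,A)$, plus the weights of $\phi$ and $\psi$ of negative index, minus the roots of negative index.
The first part has Euler class $\mathsf{e}$, and the rest turns $[\ ]^\circ$ into $[\ ]$.
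So the localization formula gives
\begin{align}
\notag\Xi|_{x_K}&=\mathsf{e}\sum_sy_k^{|s|}\frac{\prod_{j,j'\in J}[\nu_j-\nu_{j'}]_{s_j-s_{j'}}}{\prod_{j\in J}\bigl(\prod_{j'}[\nu_j-\nu_{j'}]_{s_j-n_{j'}}\prod_i[\mu_i-\nu_j]_{m_i-s_j}\bigr)}\\
\label{xi}&=\mathsf{e}\,\mathsf{c}\,y_k^{n_J}\,\Phi_J\bigl(\tilde\nu,\tilde\mu;(-1)^{v-1+N_a}y_k\bigr).
\end{align}
In the second line, the first rule of \eqref{rules} extracts $\mathsf{c}$.
The third rule turns the root factors into $(-1)^{(v-1)|l|}\Delta(\tilde\nu_J+lz)/\Delta(\tilde\nu_J)$.
We also used $1/[x]_{-l}=(-1)^l[-x-z]_l$.

The fixed points of the spaces $E'(s')$ over $x_K$ are given by $s'_j=n_j-l_j$ with $l\in\mathbb{Z}_{\geq0}^K$.
In the same way,
\begin{align}
\Xi'|_{x_K}=\sum_{s'}\frac{(y_k')^{|s'|}\prod_{j,j'\in K}[\nu_j-\nu_{j'}]_{s'_j-s'_{j'}}}{\prod_{j,i}[\mu_i-\nu_j]_{m_i-n_j}\prod_{j\in K}\bigl(\prod_{j'}[\nu_{j'}-\nu_j]_{n_{j'}-s'_j}\prod_i[\nu_j-\mu_i]_{s'_j-m_i-1}\bigr)}.
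\end{align}
For $j\in K$, the first two rules of \eqref{rules} give
\begin{align}
\frac{1}{[\mu_i-\nu_j]_{m_i-n_j}\,[\nu_j-\mu_i]_{s'_j-m_i-1}}=(-1)^{m_i-s'_j+1}(\mu_i-\nu_j)\,[\tilde\mu_i-\tilde\nu_j]_{l_j}.
\end{align}
These signs multiply to $\sigma^{N_a+\deg A}(-1)^{N_a|s'|}$, and $((-1)^{N_a}y_k')^{|s'|}=y_k^{|l|-n_K}$.
Treating the other factors as before, we obtain
\begin{align}\label{xiprime}
\Xi'|_{x_K}=\sigma^{N_a+\deg A}\,\mathsf{e}\,\mathsf{c}\,y_k^{-n_K}\,\Phi'_K\bigl(\tilde\nu,\tilde\mu;(-1)^{v'-1}y_k\bigr).
\end{align}

Now apply Corollary \ref{corkaji} with $u=(-1)^{v-1+N_a}y_k$.
Then $(-1)^{N_f-N_a}u=(-1)^{v'-1}y_k$.
We have $u=-\sigma y_k$ if $N_a=N_f$, and $u=\sigma y_k$ if $N_a=N_f-1$.
Since $\sum\tilde\mu_i-\sum\tilde\nu_j=D+(\deg A-\deg F)z$, in all three cases
\begin{align}
C(u)=\Lambda^{v'+\deg A-\deg F}e^{\tau/z}.
\end{align}
As $n_J+n_K=\deg F$, \eqref{xi} and \eqref{xiprime} give \eqref{local}.
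\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmut}]
Fix a dominant cocharacter $\lambda$ of $G_0$.
Let $P(\lambda)\subset G_0$, $R(\lambda)\subset R$ and $\gamma_0(\lambda)$ be defined as in \eqref{eqI}, using $G_0$ and $R$.
Grade the summand of $F$ for an arrow $f$ by its $\lambda$-weights plus $r_f$.
Grade the summand of $A$ for an arrow $g$ by its $\lambda$-weights minus $r_g$.
This gives a homomorphism $P(\lambda)\times T\to\hat P$, and
\begin{align}\label{degs}
\deg F=\rho_F+\sum_ib_i^+\langle{\det}_i,\lambda\rangle,\qquad
\deg A=-\rho_A+\sum_ib_i^-\langle{\det}_i,\lambda\rangle,
\end{align}
where the sums are over the gauge vertices $i\neq k$.

For $d=(\lambda,s)$, the space $V(d)$ consists of the triples with $\rho\in R(\lambda)$ and with $\phi$, $\psi$ filtered, and $\gamma(d)=\gamma_0(\lambda)\gamma_k(s)$.
For $d'=(\lambda,s')$, the charges of the new arrows show that $V'(d')$ is given by $\rho\in R(\lambda)$ and the filtration conditions which define $E'(s')$.
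Also $\gamma'(d')=\gamma_0(\lambda)\gamma_k'(s')$.

Consider the proper equivariant map
\begin{align}
g_\lambda:G_0\times_{P(\lambda)}\bigl(R(\lambda)\times Y'_+\bigr)\longrightarrow U'.
\end{align}
The function $[W]$ has charge $1$, so it vanishes when $\rho\in R(\lambda)$ and $M$ is filtered.
Hence $W'\circ g_\lambda=\omega$.
Restriction to $P(\lambda)\times T$, followed by $g_{\lambda*}$, therefore maps $H_{\hat P}(Y'_+,\omega)$ to $H_{G_0}(U',W')$, and then to $\mathcal{H}'$.

Let $y^\lambda I_\lambda(y_k)$ be the sum of the terms of $I$ with $d=(\lambda,s)$, and define $I'_\lambda(y_k')$ similarly.
The map $\mathrm{ev}_{d'}$ is obtained from $G_0\times_{P(\lambda)}(R(\lambda)\times E'(s'))\to U'$ by restricting to the stable locus and dividing by $G_0$.
The map $\mathrm{ev}_d$ comes in the same way from a proper map to $U$.
Its base change along $\pi$ adds the free variable $p$, and so has source $G_0\times_{P(\lambda)}(R(\lambda)\times E(s))$.
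Both maps to $U'$ factor through $g_\lambda$.
Therefore, in $\mathcal{H}'$,
\begin{align}
\kappa(I_\lambda)=g_{\lambda*}\bigl(\gamma_0(\lambda)\,\Xi\bigr),\qquad
I'_\lambda=g_{\lambda*}\bigl(\gamma_0(\lambda)\,\Xi'\bigr).
\end{align}
The class $D$ is $G_0\times T$-equivariant, so $e^{\tau/z}$ commutes with $g_{\lambda*}$.
By Proposition \ref{proplocal}, \eqref{degs} and \eqref{cluster},
\begin{align}
y^\lambda\kappa(I_\lambda)=\sigma^{N_a+\rho_A}\,y_k^{\rho_F}\,\Lambda^{v'-\rho_F-\rho_A}\,e^{\tau/z}\,(y')^\lambda I'_\lambda .
\end{align}
Summing over $\lambda$ gives \eqref{main}.
\end{proof}

\subsection{Removal of $2$-cycles}\label{subsec2cyc}
A mutation is usually followed by the removal of $2$-cycles, which consists of two operations \cite{DWZ}.

\begin{prop}\label{prop2cyc}
\begin{itemize}
\item[(1)] An automorphism of the path algebra which preserves the vertices, the charges and the $T$-characters does not change $Z$, $\mathcal{H}$ or $I$.
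\item[(2)] Suppose that $W=W_0+\tr(c'c)$, where $c:i\to j$ and $c':j\to i$ are arrows with $i\neq j$ which do not occur in $W_0$.
Let $Z_0$, $\mathcal{H}_0$, $I_0$ belong to the model without $c$ and $c'$.
Then $Z_0\cong Z$, and there is an isomorphism $\kappa:\mathcal{H}_0\to\mathcal{H}$ with
\begin{align}
I(y)=(-1)^{(r_c+1)v_iv_j}\,\kappa(I_0)\big|_{y_i\to(-1)^{v_j}y_i,\ y_j\to(-1)^{v_i}y_j}.
\end{align}
\end{itemize}
\end{prop}
\begin{proof}
In (1), the induced automorphism of $V$ commutes with $G\times T$ and with the charge grading.
So it preserves $V^{\mathrm{s}}$ and every $V(d)$.

In (2), we have $c=c'=0$ on the critical locus.
We define $\kappa$ as before with $L=\{c=0\}$, and it is an isomorphism by Appendix \ref{app2}.
Let $E=\Hom(V_i,V_j)$, and put $m_w=\langle w,d\rangle-r_c$ for a weight $w$ of $E$.
Since $r_c+r_{c'}=1$, the weight $-w$ of $E^\vee$ has index $-m_w-1$.
So the two arrows contribute $E(d)\oplus E(d)^\perp$ to $V(d)$, where $E(d)$ is spanned by the weights with $m_w\geq0$.
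The pair $\pm w$ contributes to $\gamma(d)$ the sign $(-1)^{m_w}$ if $m_w\geq0$, and $(-1)^{m_w+1}$ if $m_w<0$.

Work equivariantly for the stabilizer of $E(d)$ in $GL(E)$.
By the half-space argument of Lemma \ref{lemminj}, $H(E\oplus E^\vee,\tr(c'c))$ is free of rank one on the class $[0\oplus E^\vee]$.
Comparing Euler classes gives $[E(d)\oplus E(d)^\perp]=(-1)^{\dim E(d)}[0\oplus E^\vee]$.
Pushing forward as in the proof of Theorem \ref{thmmut}, we see that the $d$-th terms of $I$ and $\kappa(I_0)$ differ by $\prod_w(-1)^{m_w+1}$.
This is the stated sign.
\end{proof}
Thus Theorem \ref{thmmut} also holds, with these signs, for the reduced mutation.
Here the reduction must be possible by a polynomial substitution.
In general \cite{DWZ} uses infinite series, and then only the unreduced mutation is a model in our sense.

\section{Specialization to Gromov--Witten invariants}\label{secgw}
In this section the critical locus is smooth, and we pass from $I$-functions to invariants of all genera.

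\begin{defn}
A model is \emph{geometric} if the following conditions hold.
\begin{itemize}
\item[(i)] Every semistable critical point is stable, $Z$ is smooth and connected, and $Z^T$ is proper.
\item[(ii)] The $H^*(Z)$-module $\mathcal{H}$ is free on one generator $\mathbf{1}$, and $I=y^{d_0}\hat I\,\mathbf{1}$ with $\hat I=1+(\mbox{terms of positive degree in }y)$.
\end{itemize}
\end{defn}
For example, take $W=0$ and $r=0$.
Then (ii) holds with $d_0=0$, because $X(d)\neq\emptyset$ and $d\neq0$ imply $\langle\theta,d\rangle>0$.
So every nonempty quiver variety with $V^{\mathrm{ss}}=V^{\mathrm{s}}$ and $X^T$ proper is geometric.

In a geometric model, the Hessian of $W$ is nondegenerate on the normal bundle $N$ of $Z$.
Let $N_+$ be a maximal real subbundle on which it is positive definite.
For a curve class $\beta$ on $Z$, we put
\begin{align}
\mathsf{Q}^\beta=(-1)^{\int_\beta w_2(N_+)}\prod_iy_i^{\int_\beta c_1(V_i)}.
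\end{align}
For a complete intersection this sign is the one found by Chang--Li \cite{CL}.
We denote by $\{\ \}_+$ the part with nonnegative powers of $z$, or of the cotangent line class $\psi$.

\begin{defn}
Let $\mathsf{m}(z)=\{z\hat I-z\}_+$.
For $2g-2+n>0$ and $\gamma_1,\ldots,\gamma_n\in H^*(Z)[\psi]$, we put
\begin{align}\label{corr}
\lla\gamma_1,\ldots,\gamma_n\rra_g(y)=\sum_\beta\sum_{h\geq0}\frac{\mathsf{Q}^\beta}{h!}\bigl\langle\gamma_1,\ldots,\gamma_n,\mathsf{m}(-\psi),\ldots,\mathsf{m}(-\psi)\bigr\rangle^Z_{g,n+h,\beta},
\end{align}
where $\langle\ \rangle^Z$ are the $T$-equivariant Gromov--Witten invariants of $Z$.
\end{defn}
\begin{rem}
The series \eqref{corr} is the Gromov--Witten potential of $Z$ written in the K\"ahler variables of the quiver.
For projective quotients of affine local complete intersections, Zhou's wall-crossing theorem \cite{Zho} identifies this expression with the generating function of $0^+$-stable quasimap invariants.
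In the other cases we take \eqref{corr} as the definition.
\end{rem}

\begin{thm}\label{thmgenus}
In the setting of Theorem \ref{thmmut}, suppose that the model is geometric.
Then its mutation is geometric.
Put $n_0=v'-\rho_F-\rho_A+\sum_{i\neq k}(b_i^--b_i^+)d_{0,i}$.
Under \eqref{cluster}, for all $g$ and $n$ with $2g-2+n>0$ we have
\begin{align}\label{allgenus}
\lla\gamma_1,\ldots,\gamma_n\rra_g(y)=\Lambda^{-n_0(2g-2+n)}\,\lla\{e^{\tau/\psi}\gamma_1\}_+,\ldots,\{e^{\tau/\psi}\gamma_n\}_+\rra'_g(y').
\end{align}
\end{thm}
\begin{proof}
Condition (i) for the mutation follows from Proposition \ref{propcrit}.
By Theorem \ref{thmmut}, condition (ii) holds with $\mathbf{1}'=\pm\kappa(\mathbf{1})$ and $d'_{0,i}=d_{0,i}$ for $i\neq k$, and
\begin{align}\label{hatI}
\hat I(y)=\Lambda^{n_0}e^{\tau/z}\hat I'(y').
\end{align}

By \eqref{normal}, the fibers of $\pi$ give an isotropic subbundle $\Hom(A,V_k')$ of $N'$.
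Its orthogonal complement modulo itself is $N$.
Hence $N'_+\cong N_+\oplus\Hom(V_k',A)$ as real bundles, and
\begin{align}
w_2(N'_+)=w_2(N_+)+v'c_1(A)+N_ac_1(V_k')\pmod 2.
\end{align}
On $Z$ there is an exact sequence $0\to V_k'\to F\to V_k\to0$.
Together with \eqref{cluster}, these facts give
\begin{align}\label{novikov}
(\mathsf{Q}')^\beta=\mathsf{Q}^\beta\Lambda^{\int_\beta D}=\mathsf{Q}^\beta e^{\int_\beta\tau},
\end{align}
where the scalar part of $\tau$ has integral $0$.

Write $\mathcal{C}(\mathsf{J};\mathsf{Q};\gamma)$ for the right-hand side of \eqref{corr} with $\hat I$ replaced by a series $\mathsf{J}$ of the same form.
We use the standard string, divisor and dilaton equations.
They have no exceptional terms here, since $2g-2+n>0$.

For $\mathsf{J}_t=e^{t\tau/z}\mathsf{J}$ we have $\partial_t\mathsf{m}_t=\tau+\{\tau\mathsf{m}_t/z\}_+$.
So $\partial_t$ inserts $\tau-\{\tau\mathsf{m}_t(-\psi)/\psi\}_+$ at a new marked point.
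By the string and divisor equations, inserting $\tau$ gives $\int_\beta\tau$ times the invariant, plus the terms in which one other insertion $\gamma$ is replaced by $\{\tau\gamma/\psi\}_+$.
The terms coming from the insertions $\mathsf{m}_t$ cancel.
Hence $\mathcal{C}(\mathsf{J}_t;\mathsf{Q}e^{-t\tau};\{e^{-t\tau/\psi}\gamma\}_+)$ does not depend on $t$, and
\begin{align}\label{divisor}
\mathcal{C}(e^{\tau/z}\mathsf{J};\mathsf{Q};\gamma)=\mathcal{C}(\mathsf{J};\mathsf{Q}e^{\tau};\{e^{\tau/\psi}\gamma\}_+).
\end{align}
For $\mathsf{J}_t=\Lambda^t\mathsf{J}$, the derivative inserts $(\mathsf{m}_t(-\psi)-\psi)\log\Lambda$.
By the dilaton equation, this multiplies the $h$-th term by $(h-(2g-2+n+h))\log\Lambda$.
So
\begin{align}\label{dilaton}
\mathcal{C}(\Lambda^{n_0}\mathsf{J};\mathsf{Q};\gamma)=\Lambda^{-n_0(2g-2+n)}\,\mathcal{C}(\mathsf{J};\mathsf{Q};\gamma).
\end{align}
Now \eqref{allgenus} follows from \eqref{hatI}--\eqref{dilaton}.
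\end{proof}

\begin{rem}
For primary insertions, $\{e^{\tau/\psi}\gamma\}_+=\gamma$.
If $N_a\neq N_f$, then $\Lambda=1$, and the primary potentials are equal.
In the semi-positive case $\hat I=I_0+I_1/z+O(z^{-2})$, the usual normalization multiplies \eqref{corr} by $I_0^{2g-2+n}$.
By \eqref{hatI}, the normalized primary potentials are then equal for $N_a=N_f$ as well.
\end{rem}

\begin{cor}
Start from a nonempty quiver variety with $V^{\mathrm{ss}}=V^{\mathrm{s}}$ and $X^T$ proper.
Apply any finite sequence of mutations in matching phases, with or without removing $2$-cycles.
Every model obtained is geometric, and the mutation conjecture holds in all genera, in the form \eqref{allgenus}, at each step.
\end{cor}
\begin{proof}
Use Theorem \ref{thmgenus} and Remark \ref{remphase}.
Removing a $2$-cycle changes $N_+$ by the summand $E=\Hom(V_i,V_j)$.
The resulting sign $(-1)^{\int_\beta c_1(E)}$ is the change of variables in Proposition \ref{prop2cyc}, so \eqref{corr} is preserved.
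\end{proof}

\section{Summary and discussions}\label{secsum}
Theorem \ref{thmmut} proves the mutation conjecture for the $I$-function of any integrally graded quiver with potential, in all matching phases.
Its hypergeometric content is Kajihara's formula, which Lemma \ref{lemminj} lifts from fixed points to relative cohomology.
Theorem \ref{thmgenus} gives the conjecture in all genera for geometric models.

The following questions are not settled here.
\begin{itemize}
\item[(1)] For a non-geometric model, higher genus invariants belong to the theory of the gauged linear sigma model \cite{FJR}. We have compared only the state spaces and the $I$-functions.
\item[(2)] We used only the limit $q\to1$ of \eqref{kaji}. The full formula should give a $K$-theoretic mutation formula with level structures, extending the Grassmannian case \cite{DW}.
\item[(3)] Fractional charges lead to orbifold curves and twisted sectors. They are excluded by Definition \ref{defmodel}.
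\item[(4)] When $N_a=N_f$, the phases $\theta_k>0$ and $\theta_k<0$ should be related by analytic continuation in $y_k$. One may ask whether the connection formula also lifts to the state spaces.
\end{itemize}

\appendix
\section{Appendix}\label{app}

\subsection{Finiteness in \eqref{eqI}}\label{app1}
Suppose that $x\in V(d)\cap V^{\mathrm{s}}$.
Let $\Sigma$ be the set of weights at which $x$ has a nonzero component.
By stability, every nonzero rational cocharacter $\lambda$ of the diagonal torus with $\langle w,\lambda\rangle\geq0$ for all $w\in\Sigma$ satisfies $\langle\theta,\lambda\rangle>0$.
So for any constant $c$, the rational polyhedron
\begin{align}
\{d\mid \langle w,d\rangle\geq r_w\ (w\in\Sigma),\ \langle\theta,d\rangle\leq c\}
\end{align}
has trivial recession cone, and it is bounded.
There are finitely many sets $\Sigma$.
Hence only finitely many $d$ with $\langle\theta,d\rangle\leq c$ have $X(d)\neq\emptyset$.

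\subsection{The isomorphism on stalks}\label{app2}
We recall the proof of this standard case of the Thom--Sebastiani theorem.
Let $W'=W(u)+\sum_{i=1}^cm_ip_i$ and $L=\{m=0\}$, and let $u_0$ be a critical point with $W(u_0)=0$.
Put $m=\xi+\eta$ and $\bar p=\xi-\eta$, so that
\begin{align}
\re W'=\re W+|\xi|^2-|\eta|^2.
\end{align}
Consider the neighborhoods $O\times B_\xi\times B_\eta$ of $(u_0,0,0)$, where the balls have radius $\varepsilon$ and $|W|<\varepsilon^2/2$ on $O$.
They are cofinal among all neighborhoods.

Contracting $\eta$ to $0$ increases $\re W'$, so we may restrict to $\eta=0$.
There the inclusion
\begin{align}
\{\re W+|\xi|^2>0\}\subset\{\re W>0\}\cup\{\xi\neq0\}
\end{align}
is an isomorphism on cohomology.
Indeed, both sets contain $\{\re W>0\}$, and their parts with $\xi\neq0$ retract radially onto $\{|\xi|=0.9\,\varepsilon\}$, so the Mayer--Vietoris sequence applies.
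The submanifold $L$ meets $\{\eta=0\}$ transversally along $\xi=0$.
Therefore $\iota_*\pi^*$, restricted to $\eta=0$, is the Thom isomorphism
\begin{align}
H(O,W)\longrightarrow H^*\bigl((O,\{\re W>0\})\times(B_\xi,B_\xi\setminus0)\bigr).
\end{align}
Passing to the limit over neighborhoods gives the isomorphism on stalks.

\end{document}
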